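\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\Wall}{Wall}
\DeclareMathOperator{\Int}{Int}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\TT}{\widehat{\mathbb{T}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\lra}{\leftrightarrow}

\begin{document}

\title[Ising Droplets in Three and More Dimensions]
{Power--Law Bounds on Boundary Fluctuations \\
for Ising Droplets \\
in Three and More Dimensions}
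\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Ising model on a torus of side $N$ in dimension $d\ge3$, at any temperature below the critical one, we study the droplet produced by fixing the total magnetization. This droplet is known to approach a Wulff shape in $L^1$, with no rate. We show that its boundary is within Hausdorff distance $N^{1-\delta}$ of the boundary of a Wulff shape, where $\delta>0$ depends only on $d$. Outside a shell of that width the two phases are pure down to logarithmic scales, so no hairs or secondary droplets occur there. At low temperature exactly one Peierls contour has more than logarithmic size. This extends the Dobrushin--Koteck\'y--Shlosman theorem to all dimensions. We also obtain a power-law error term in the surface-order large deviations of the magnetization.
\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

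Take an Ising model on a $d$-dimensional torus of side $N$, at an inverse temperature $\beta>\beta_c$, with spontaneous magnetization $m^*$. Fix the magnetization per site at a value somewhat above $-m^*$. The system meets this constraint by placing a droplet of the plus phase in a sea of the minus phase. Wulff's principle predicts that the droplet has the shape of least surface tension for its volume. One wants to derive this from the microscopic model, and to know how far the actual boundary strays from the ideal one.

In the plane there are strong answers. Dobrushin, Koteck\'y and Shlosman \cite{DKS} at low temperature, and Ioffe and Schonmann \cite{IS} for all $\beta>\beta_c$, showed that there is one large contour, that its Hausdorff distance from a Wulff curve is at most $N^{3/4+o(1)}$, and that all other contours have size $O(\log N)$. For the corresponding random cluster droplet, Alexander \cite{Al01} lowered the exponent to $2/3$, proved a single droplet theorem, and bounded the average distance from the boundary to its convex hull by $N^{1/3+o(1)}$. Hammond \cite{Ha1,Ha2} later found the exact order of the maximum of that distance.

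For $d\ge3$ much less is known. The Wulff construction was justified by Cerf \cite{Ce} for percolation, and by Bodineau \cite{Bo99} and Cerf and Pisztora \cite{CP} for the Ising model; by \cite{Bo05,Bo06} the latter results hold for all $\beta>\beta_c$. These are $L^1$ theorems. They say that the droplet differs from a Wulff shape by a set of volume $o(N^d)$. They rest on compactness and give no rate. They also allow the droplet to carry hairs as long as its diameter, and to be accompanied by other droplets of any size $o(N)$. The contrast with the planar theory is discussed in \cite{BIV} and \cite{Sh}. The closest Hausdorff-type result we know is that of Bodineau and Ioffe \cite{BI}. Assuming strict convexity of the surface tension, they proved a stability property in Hausdorff distance for a coarse-grained interface imposed by boundary conditions.

In this paper we prove the Hausdorff form of the Wulff theorem, with a power-law rate, for all $d\ge3$ and all $\beta>\beta_c$, conditioning on the exact value of the magnetization. No smoothness or strict convexity of the surface tension is assumed. The two deep inputs about the model are the coarse graining of Pisztora \cite{Pi}, valid up to $\beta_c$ by \cite{Bo05}, and the mixing theorem of Duminil-Copin, Goswami and Raoufi \cite{DGR}.

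\section{Definitions, Heuristics and Main Results}\label{S:main}

Fix $d\ge3$ and $\beta>\beta_c$, and put
\[
  \gamma=\frac{d-1}{d},\qquad \alpha=\frac1{5(d+4)},\qquad p=1-e^{-2\beta}.
\]
Let $\T=(\ZZ/N\ZZ)^d\subset\TT=(\RR/N\ZZ)^d$. A \emph{bond} is a pair of nearest neighbors, viewed as a closed segment when convenient. We write $\Lambda_r(x)$ and $\partial\Lambda_r(x)$ for the sets of sites at sup-distance at most $r$ and exactly $r$ from $x$, and omit $x$ when $x=0$. Sites at sup-distance $1$ are \emph{$*$-adjacent}. Diameters of clusters and contours are taken in the sup-distance. Other distances, including the Hausdorff distance $d_H$, are Euclidean. The symbol $|\cdot|$ denotes cardinality, volume or area, as appropriate. For $E\subset\T$ let $\partial_bE$ be the set of bonds joining $E$ to its complement, let $\widehat E\subset\TT$ be the union of the unit cubes centered in $E$, and let $\eta_E$ be the function equal to $1$ on $E$ and $-1$ off $E$.

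The Ising model gives $\sigma\in\{-1,1\}^{\T}$ a weight $\exp(\beta\sum_{\langle xy\rangle}\sigma_x\sigma_y)$. We let $P$, with expectation $\EE$, be its joint construction \cite{ES} with the FK model. Thus the bond configuration $\omega$ has the FK law with parameters $(p,2)$, and its open clusters receive independent fair signs. Let $M=\sum_x\sigma_x$. For each possible value $m$ of $M$ define
\[
  P_m=P(\,\cdot\mid M=m),\qquad f(m)=-\log P(M=m),\qquad V(m)=\frac{m+m^*N^d}{2m^*}.
\]
Here $V(m)$ is the volume of a droplet which accounts for the magnetization $m$.

For an orthonormal basis $\nu,e_2,\dots,e_d$, consider the box
\begin{equation}\label{E:box}
  B=\{x:|x\cdot\nu|\le L',\ |x\cdot e_j|\le L/2\text{ for }j\ge2\}.
\end{equation}
Let $\mathbf Z_B^+$ and $\mathbf Z_B^\pm$ be the Ising partition functions in $B\cap\ZZ^d$ with boundary spins $+1$ and $\operatorname{sign}(x\cdot\nu)$ respectively, where $\operatorname{sign}0=1$. The \emph{surface tension} is
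\begin{equation}\label{E:tau}
  \tau(\nu)=\lim_{L,L'\to\infty}L^{1-d}\log(\mathbf Z_B^+/\mathbf Z_B^\pm).
\end{equation}
The limit exists however $L$ and $L'$ tend to infinity, it depends only on $\nu$, and its homogeneous extension is a norm (\cite{MMR}, \cite{LP}; see also \cite{BIV}).

Call a norm or a set \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. For a symmetric norm $g$, such as $\tau$, let
\[
  \K_g=\{x:x\cdot\nu\le g(\nu)\text{ for all }\nu\},\qquad w(g)=d|\K_g|^{1/d},
\]
and let $\K_g(V)$ be the dilate of $\K_g$ with volume $V$. This is the \emph{Wulff shape}. For a set $A$ of finite perimeter, $\W_g(A)$ is the integral of $g(\text{unit normal})$ over the boundary of $A$. One has $\W_g(\K_g(V))=w(g)V^\gamma$.

On a torus, slabs compete with Wulff shapes when the volume fraction is large, so this fraction must be restricted. We fix $v_0=v_0(d)\in(0,1/4]$ so small that every symmetric convex body of volume at most $2v_0$ lies in the ball of radius $1/10$ about $0$, and so small that Lemma \ref{L:stability} holds. Throughout, $J$ is a compact subinterval of $(0,v_0)$, and $\M(J)$ is the set of possible values $m$ with $V(m)/N^d\in J$.

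Near $\beta_c$ the Peierls contours need not locate the phases, so we use clusters. A site $x$ is \emph{$k$-good} if the restriction of $\omega$ to $\Lambda_{4k}(x)$ has exactly one cluster of diameter at least $k$, and this cluster joins $\Lambda_k(x)$ to $\partial\Lambda_{4k}(x)$. We call it the \emph{local cluster} of $x$. Let
\[
  \ell=\lceil K\log N\rceil,
\]
where $K$ is a sufficiently large constant depending only on $d$ and $\beta$. \emph{Good} means $\ell$-good, and a cluster is \emph{large} if its diameter is at least $\ell$. Let $Z^+$ and $Z^-$ be the sets of good sites whose local cluster has spin $+1$ and $-1$, and write $Z=Z^+$. The remaining sites form the \emph{interface} $\I$. Finally, let $\bar\sigma_x$ be the average spin in $\Lambda_r(x)$ for $r=\lfloor(\log N)^3\rfloor$.

\begin{theorem}\label{T:main}
Let $d\ge3$, $\beta>\beta_c$ and $0<\delta<\alpha/(2d)$. With $P_m$-probability tending to $1$ as $N\to\infty$, uniformly in $m\in\M(J)$, there is a translate $W\subset\TT$ of $\K_\tau(V(m))$ for which the following hold. Let $D^+$ and $D^-$ be the sets of sites inside and outside $W$ at distance more than $N^{1-\delta}$ from $\partial W$.
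\begin{enumerate}
\item[(i)] $d_H(\I,\partial W)\le N^{1-\delta}$.
\item[(ii)] For each sign, exactly one large cluster $C^\pm$ meets $D^\pm$. Its spin is $\pm1$, and
\[
  d_H(C^+,W)\le N^{1-\delta},\qquad d_H(C^-,\TT\setminus W)\le N^{1-\delta}.
\]
\item[(iii)] $|\bar\sigma_x\mp m^*|\le(\log N)^{-1/2}$ for every $x\in D^\pm$.
\end{enumerate}
\end{theorem}

By (i), the maximum local roughness of $\I$ in the sense of \cite{Al01}, that is, its greatest distance from the boundary of its convex hull, is at most $2N^{1-\delta}$.

Theorem \ref{T:main} does not exclude further large clusters lying entirely in the shell between $D^+$ and $D^-$. At low temperature we can treat the shell too. A \emph{plaquette} is the closed unit $(d-1)$-cube bisecting a bond. A \emph{contour} is a connected component of the union of the plaquettes separating opposite spins, and it is \emph{large} if its diameter is at least $\ell$.

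\begin{theorem}\label{T:single}
There exists $\beta_0(d)$ such that for $\beta\ge\beta_0(d)$ the following may be added to the conclusions of Theorem \ref{T:main}: there is exactly one large contour $\Gamma$, and $d_H(\Gamma,\partial W)\le N^{1-\delta}$.
\end{theorem}

The rate in these theorems is tied to the following estimate.

\begin{theorem}\label{T:free}
Let $d\ge3$ and $\beta>\beta_c$. There exists $C=C(d,\beta,J)$ such that for large $N$ and all $m\in\M(J)$,
\[
  \bigl|\log P(M=m)+w(\tau)V(m)^\gamma\bigr|\le CN^{d-1-\alpha}(\log N)^{d+2}.
\]
\end{theorem}

The exponents are surely far from optimal. Interfaces in $d\ge3$ are believed to fluctuate at most logarithmically, which suggests that Theorem \ref{T:main} holds for every $\delta<1$.

We now describe informally the two obstacles to extending the planar proofs. The first is that a surface has no skeleton. To bound the probability of an irregular surface by surface tension one needs a scale on which it is flat, and a bound on its area gives no power-law flatness on any scale. We therefore smooth the surface. The cost $H(E)$ of pinning the plus phase to a set $E$ by a weak external field is translation invariant, and by the FKG inequality it is submodular. Such a functional does not increase, on average, when $E$ is replaced by the level sets of a mollification of its indicator. This follows from convexity of the Lov\'asz extension \cite{Lo}, and is used for generalized perimeters in \cite{CMP}. It gives an upper bound in terms of a finite-size surface tension. A matching lower bound holds with the same finite-size quantity, and comparing two sizes gives the rate.

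The second obstacle is that a hair of length $N$ costs only $O(N)$, far less than the error term in Theorem \ref{T:free}. Hairs must be removed by local surgery, and surgery changes $M$. In the plane, Alexander \cite[Section 6]{Al01} restores lost area by pulling the two halves of the droplet apart. We instead reflect the two halves of the torus, as in Hutchings's proof of concavity for the least area of soap bubbles \cite{Hu}. This shows that $f$ is nearly concave, and hence that its slope is at most $N^{-1+o(1)}$. We can then run a probabilistic version of the density estimates for almost minimal surfaces (see \cite{Ma}). Our surgeries cut along a section with few wrong-phase sites, a device from the $L^1$ theory \cite{Bo99,CP,BI}.

From now on $c$ and $C$ are positive constants which may change from line to line. They may depend on the fixed parameters but not on $N$ or $m$. We always assume $N$ is large.

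\section{Preliminaries---Good Sites and Mixing}\label{S:prelim}

By an \emph{FK measure} we mean one with parameters $(p,2)$ on $\T$ or on a finite subgraph of $\T$ or $\ZZ^d$, with any boundary condition. We write $\phi^\xi_U$ for the one on the bonds with both ends in $U$, with boundary condition $\xi$, and $\phi$ for the unique infinite-volume measure \cite{Bo06}. We use the FKG inequality, the domain Markov property and comparison of boundary conditions; see \cite{Gr}. We also use \emph{bounded energy}: given all other bonds, a bond is closed with probability between $1-p$ and $2(1-p)$.

The two inputs are as follows. By \cite[Theorem 3.1]{Pi} and \cite{Bo05}, there is $c_0=c_0(d,\beta)>0$ such that for large $k$ and all $\xi$,
\begin{equation}\label{E:pisz}
  \phi^\xi_{\Lambda_{8k}}(0\text{ is not $k$-good})\le e^{-2c_0k}.
\end{equation}
By \cite[Corollary 1.4]{DGR}, if $A$ depends on the bonds of $\Lambda_k$ and $B$ on the bonds not in $\Lambda_{2k}$, then
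\begin{equation}\label{E:dgr}
  |\phi(A\cap B)-\phi(A)\phi(B)|\le e^{-ck}\phi(A)\phi(B).
\end{equation}

Let $B$ be the event that the bonds of $\Lambda_{2k+1}$ not in $\Lambda_{2k}$ are all open, or all closed. Then (\ref{E:dgr}) shows that the wired and free probabilities in $\Lambda_{2k}$ for a bond at $0$ to be open differ by at most $2e^{-ck}$. Monotone coupling now gives \emph{weak mixing}: if two FK measures live on graphs containing $\Lambda_k(x)$ for every endpoint $x$ of a bond set $S$, then their marginals on $S$ differ in total variation by at most $C|S|e^{-ck}$. Also, since $m^*=\phi(0\lra\infty)$, applying (\ref{E:pisz}) on the scales $4^jk$ gives
\begin{equation}\label{E:theta}
  |\phi(0\lra\partial\Lambda_k)-m^*|\le Ce^{-ck}.
\end{equation}

The local cluster of a $k$-good site $x$ contains a path of diameter at least $k$ in $\Lambda_{2k}(x)$. Hence the local clusters of $*$-adjacent $k$-good sites intersect. In particular no site of $Z^+$ is $*$-adjacent to a site of $Z^-$, and $|\partial_bZ|\le2d|\I|$. Note also that a large cluster containing a good site contains the local cluster of that site.

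We will use the standard isoperimetric inequality: if $B$ is $\T$ or a box with sides in ratio at most $2$, $A\subset B$, and $j$ bonds join $A$ to $B\setminus A$, then
\begin{equation}\label{E:iso}
  \min(|A|,|B\setminus A|)^\gamma\le Cj.
\end{equation}

Let $\chi_x$ be the indicator of $x\lra\partial\Lambda_\ell(x)$.

\begin{lemma}\label{L:local}
Let $D\subset\T$, let $|a_x|\le1$ for $x\in D$, and let $\psi$ be an FK measure on a graph containing $\Lambda_{8\ell}(x)$ for all $x\in D$. For $j>0$ and $t\ge2$,
\begin{gather}
  \psi(|\I\cap D|\ge j)\le\exp\bigl(-c_0\ell\lceil j/(33\ell)^d\rceil\bigr),\label{E:bad}\\
  \psi\Bigl(\Bigl|\sum_{x\in D}a_x(\chi_x-m^*)\Bigr|>t\Bigr)\le C\ell^d\exp\Bigl(-\frac{ct^2}{\ell^{2d}|D|}\Bigr).\label{E:azuma}
\end{gather}
For fixed $\omega$, the bound in (\ref{E:azuma}) also holds for the sum $\sum_{x\in D}a_x\sigma_x(1-\chi_x)$, provided the clusters contributing to it have independent fair signs.
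\end{lemma}

\begin{proof}
Among $j$ sites one can find $k=\lceil j/(33\ell)^d\rceil$ whose cubes $\Lambda_{8\ell}$ are disjoint. By (\ref{E:pisz}) the left side of (\ref{E:bad}) is at most $(N^de^{-2c_0\ell})^k\le e^{-c_0\ell k}$.

For (\ref{E:azuma}), split $D$ into at most $C\ell^d$ classes, each consisting of sites at mutual sup-distance more than $4\ell$. By weak mixing and (\ref{E:theta}), the conditional mean of $\chi_x$ given the earlier variables of its class is within $N^{-d}$ of $m^*$. Apply Azuma's inequality to each class.

The last sum has the form $\sum_C\sigma_Cb_C$ over clusters $C$, with $|b_C|\le(2\ell)^d$ and $\sum|b_C|\le|D|$. Hoeffding's inequality applies.
\end{proof}

In particular,
\begin{equation}\label{E:area}
  P(|\I|>\ell^dN^{d-1})\le e^{-c\ell N^{d-1}}.
\end{equation}

\begin{lemma}\label{L:bulk}
Let $|a_x|\le1$ for $x\in\T$. Outside an event of $P$-probability at most $\exp(-N^{d-3/4})$,
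\[
  |\I|\le N^{d-2/3}\qquad\text{and}\qquad\Bigl|\sum_xa_x\bigl(\sigma_x-m^*\eta_Z(x)\bigr)\Bigr|\le N^{d-1/4}.
\]
\end{lemma}

\begin{proof}
By (\ref{E:bad}) the first inequality fails with probability at most $\exp(-cN^{d-2/3}\ell^{-d})$. Assume it holds, and write
\[
  \sigma_x-m^*\eta_Z(x)=\sigma_x(1-\chi_x)+\eta_Z(x)(\chi_x-m^*)+(\sigma_x-\eta_Z(x))\chi_x .
\]
The third term vanishes off $\I$. To the first two apply Lemma \ref{L:local} with $t=N^{d-1/4}/3$, which gives probability $\exp(-N^{d-1/2-o(1)})$. For the second we need a union bound over the possible $Z$. A set is determined up to complementation by its bond boundary, so there are at most $\exp(CN^{d-2/3}\log N)$ of these.
\end{proof}

We next define the finite-size surface tension. For a large integer $n$ let
\[
  \kappa=n^{-\alpha},\qquad s=\kappa^{d+2}n,\qquad h=\kappa s=n^{4/5+\alpha}.
\]
When working on $\T$ we always take $n\in\{N,2N\}$. A \emph{tile} with normal $\nu$ is a box congruent to $[0,s]^{d-1}\times[-h,h]$ whose short edges are parallel to $\nu$. Its two large faces are its \emph{top} and \emph{bottom}, with $\nu$ pointing up. Its other faces are its \emph{sides}. Let $\Cut(R)$ be the event that no open path in the tile $R$ joins a site within distance $1$ of the top to a site within distance $1$ of the bottom. Define
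\[
  \tau_n(\nu)=\min\bigl\{-s^{1-d}\log\phi(\Cut(R)):R\text{ a tile with normal }\nu\bigr\}.
\]
Up to lattice translation only finitely many events occur here. By bounded energy, $\tau_n\le C$. Let $R^t$ be the closed $t$-neighborhood of $R$. The proof of the next lemma follows Alexander's passage from weak mixing to ratio weak mixing (\cite{Al98}, \cite[Lemma 3.2]{Al01}).

\begin{lemma}\label{L:ratio}
For large $n$, every tile $R$ and every $\xi$,
\[
  \tfrac14\phi(\Cut(R))\le\phi^\xi_{R^h}(\Cut(R))\le4\phi(\Cut(R)).
\]
\end{lemma}

\begin{proof}
Write $A=\Cut(R)$. It suffices to show $\phi^\xi_{R^h}(A)\le4\phi^{\xi'}_{R^h}(A)$ for all $\xi,\xi'$. Let $S$ be the set of bonds with both ends in $R^{3h/4}\setminus R^{h/4}$. The other bonds of $R^h$ fall into an inner and an outer set. Let $\Sigma$ be the set of sites within sup-distance $1/2$ of the boundary of $R^{h/2}$. It is $*$-connected, and it meets every path from an inner bond to an outer bond. Let $G$ be the event that all its sites are $\lfloor h/(100d)\rfloor$-good. This event depends only on $S$.

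If $\omega_S\in G$, then at most one cluster of $\omega_S$ touches both inner and outer bonds. The cluster count then splits into an inner and an outer term. So the conditional probability $q(\omega_S)$ of $A$ does not depend on the boundary condition.

Let $\pi,\pi',\pi_A$ be the laws of $\omega_S$ under $\phi^\xi_{R^h}$, $\phi^{\xi'}_{R^h}$ and $\phi^\xi_{R^h}(\,\cdot\mid A)$. By weak mixing they are within $o(1)$ of each other in total variation, and by (\ref{E:pisz}), $\pi(G)=1-o(1)$. Thus $G'=\{\zeta\in G:\pi(\zeta)\le2\pi'(\zeta)\}$ has $\pi(G')=1-o(1)$, and so $\pi_A(G')\ge1/2$. Therefore
\[
  \phi^\xi_{R^h}(A)\le2\sum_{\zeta\in G'}\pi(\zeta)q(\zeta)\le4\sum_{\zeta\in G'}\pi'(\zeta)q(\zeta)\le4\phi^{\xi'}_{R^h}(A).\qedhere
\]
\end{proof}

\section{Lower Bounds for Droplet Probabilities}\label{S:lower}

We do not know that $\tau_n$ is convex. Let $g_n$ be the support function of the symmetric convex set
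\[
  \K^{(n)}=\{x:x\cdot\nu\le\tau_n(\nu)\text{ for all unit vectors }\nu\}.
\]
Then $g_n\le\tau_n$ on the unit sphere, and $\K_{g_n}=\K^{(n)}$. By Lemma \ref{L:compare} below, $g_n$ is a norm for large $n$. The goal of this section is the following bound.

\begin{theorem}\label{T:lower}
For $n\in\{N,2N\}$ and $m\in\M(J)$,
\[
  f(m)\le w(g_n)V(m)^\gamma+C\kappa N^{d-1}.
\]
\end{theorem}

We begin by assembling tiles into walls.

\begin{lemma}\label{L:wall}
Let $D$ be a compact convex subset of a hyperplane normal to $\nu$, with diameter at most $L$, where $L\ge s$. There are disjoint tiles $R_i$ with normal $\nu$ as follows. Their centers are within distance $d$ of $D$, and their projections on the hyperplane lie in $D$ at distance at least $s$ from its relative boundary. Let $\Wall(D)$ be the event that every $\Cut(R_i)$ occurs and that every bond meeting $D\setminus\bigcup R_i$ or a side of some $R_i$ is closed. Then for every FK measure $\psi$ on a graph containing all the $R_i^h$,
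\[
  \log\psi(\Wall(D))\ge-(\tau_n(\nu)+C\kappa)|D|-CsL^{d-2}.
\]
\end{lemma}

\begin{proof}
Let $R$ attain the minimum defining $\tau_n(\nu)$. Divide the hyperplane into cubes of side $s+2d$ parallel to the top of $R$. Keep those lying in $D$ at distance at least $s$ from its relative boundary. For each, take a lattice translate of $R$ centered within $\sqrt d/2$ of the center of the cube. There are at most $|D|s^{1-d}$ tiles. We must close at most $Chs^{d-2}=C\kappa s^{d-1}$ bonds per tile, and at most $CsL^{d-2}$ more near the relative boundary of $D$. Now use the FKG inequality, bounded energy and Lemma \ref{L:ratio}.
\end{proof}

On $\Wall(D)$, an open path which enters a tile must do so through the top or bottom, and can leave only through the same face.

\begin{lemma}\label{L:compare}
For unit vectors $\nu$ we have $\tau(\nu)\le\tau_n(\nu)+C\kappa$ for large $n$, and $\limsup_n\tau_n(\nu)\le\tau(\nu)$. Consequently $c\le g_n\le C$ on the unit sphere for large $n$, and $w(g_n)\to w(\tau)$.
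\end{lemma}

\begin{proof}
For $B$ as in (\ref{E:box}), $\mathbf Z_B^\pm/\mathbf Z^+_B$ is the wired FK probability that no open path through $B$ joins boundary sites of opposite signs. Take $L'=L$ and $D=\{x\cdot\nu=0,\ |x\cdot e_j|\le L/2+1\}$. Then $\Wall(D)$ implies this event. Letting $L\to\infty$ in Lemma \ref{L:wall} gives the first inequality.

Next take $L=s$ and $L'=h/2$. The same event now implies $\Cut(R)$ for the tile $R$ concentric with and parallel to $B$. The event is decreasing, so $\phi(\Cut(R))\ge\mathbf Z_B^\pm/\mathbf Z_B^+$. With (\ref{E:tau}) this gives the second inequality.

Thus $\K^{(n)}\supset(1-C\kappa)\K_\tau$, the sets $\K^{(n)}$ are uniformly bounded, and each point outside $\K_\tau$ is eventually outside $\K^{(n)}$. Hence $|\K^{(n)}|\to|\K_\tau|$.
\end{proof}

To reach an exact value of $M$ we use a crude estimate.

\begin{lemma}\label{L:flip}
If $m\le m'\le0$ are possible values of $M$ and $m\le-m^*N^d/2$, then
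\[
  f(m')\le f(m)+C(m'-m)^\gamma+C\log N.
\]
\end{lemma}

\begin{proof}
Assume $m<m'$ and let $r=\min(N,\lceil((m'-m)/m^*)^{1/d}\rceil)$. If $M(\sigma)=m$, then by averaging some cube of side $r$ has total spin at most $mr^d/N^d$. Reversing all its spins raises $M$ to at least $m'$. Reverse them one at a time in lexicographic order, and stop when $M=m'$. The reversed set has at most $Cr^{d-1}$ boundary bonds, so the weight changes by a factor at most $e^{Cr^{d-1}}$. Each resulting configuration has at most $N^{2d}$ preimages.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lower}]
We first approximate $\K^{(n)}$ by a polytope. The set $\K^{(n)}$ lies between balls about $0$ of fixed radii $c_1$ and $C_1$. For each $y\in\kappa\ZZ^d\setminus\K^{(n)}$ with $|y|\le3C_1$, choose a halfspace $\{x\cdot\nu\le\tau_n(\nu)\}$ which omits $y$. Let $\Pi_0$ be the intersection of these at most $C\kappa^{-d}$ halfspaces, and let $\theta=d\kappa/c_1$. Suppose $x\in\Pi_0$ and $|x|\le2C_1$. By convexity $\Pi_0$ contains the ball of radius $d\kappa$ about $(1-\theta)x$, hence the corners of a cell of $\kappa\ZZ^d$ containing that point. These corners must lie in $\K^{(n)}$, so $(1-\theta)x\in\K^{(n)}$. In particular $|x|\ne2C_1$, and it follows that
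\[
  \K^{(n)}\subset\Pi_0\subset(1-\theta)^{-1}\K^{(n)}.
\]

Let $V=V(m)$, and let $\Pi$ be the dilate of $\Pi_0$ with volume $V'=V-C_2hN^{d-1}$, where $C_2$ is chosen below. It lies within distance $N/8$ of $0$, so we may regard it as a subset of $\TT$. Let $D_j$ be its faces and $\nu_j$ their outer normals. Decomposing $\Pi_0$ into cones over its faces gives
\[
  \sum_j\tau_n(\nu_j)|D_j|=d|\Pi_0|^{1/d}(V')^\gamma\le w(g_n)V^\gamma+C\kappa N^{d-1}.
\]
Since $\kappa^{-d}sN^{d-2}\le C\kappa N^{d-1}$, Lemma \ref{L:wall} and the FKG inequality yield
\begin{equation}\label{E:walls}
  P\Bigl(\bigcap_j\Wall(D_j)\Bigr)\ge\exp\bigl(-w(g_n)V^\gamma-C\kappa N^{d-1}\bigr).
\end{equation}
By (\ref{E:area}) we may add the requirement $|\I|\le\ell^dN^{d-1}$.

Fix $\omega$ in this event. Radial projection onto the hyperplane of $D_j$ moves a point of one of its tiles by at most $Ch<s$. So each tile lies in the open cone over its face, with its bottom inside $\Pi$ and its top outside. Call a cluster \emph{inner} if it contains a site of $\Pi$ lying in no tile. Inner clusters stay in the union of $\Pi$ and the tiles. Hence for a good site $x$ at distance more than $3h$ from $\partial\Pi$, the local cluster of $x$ belongs to an inner cluster if and only if $x\in\Pi$.

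In each connected component of $\T\setminus\I$, all local clusters belong to one cluster. By (\ref{E:iso}), a component $A$ with $|A|\le N^{3/2}$ has $|A|\le CN^{1/2}|\partial_bA|$. Such components therefore contain at most $CN^{1/2}|\I|\le hN^{d-1}$ sites in all. There are at most $N^{d-3/2}$ other components. With conditional probability at least $2^{-N^{d-3/2}}$, the cluster of each of these has spin $+1$ if it is inner and $-1$ otherwise. In that case $\bigl||Z|-V'\bigr|\le ChN^{d-1}$.

By Lemma \ref{L:bulk} with $a\equiv1$, a bound of the form (\ref{E:walls}) therefore holds for the event $|V(M)-V'|\le C_3hN^{d-1}$, where $C_3$ does not depend on $C_2$. Take $C_2=C_3$. Then some $m''\in[m-ChN^{d-1},m]$ has $f(m'')\le w(g_n)V^\gamma+C\kappa N^{d-1}$. Since $(hN^{d-1})^\gamma\le C\kappa N^{d-1}$, Lemma \ref{L:flip} completes the proof.
\end{proof}

\section{Upper Bounds for Droplet Probabilities}\label{S:upper}

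In this section $n\in\{N,2N\}$, and $g$ is either $\tau$ or $g_n$. Let $\lambda=(\log N)^2/h$. For $b\in\RR^\T$ and $E\subset\T$ define
\[
  F(b)=\log\EE\exp\Bigl(\sum_xb_x\sigma_x\Bigr),\qquad H(E)=F(\lambda\eta_\T)-F(\lambda\eta_E).
\]
The functional $H$ is translation invariant, and $H(\emptyset)=H(\T)=0$. The mixed second derivatives of $F$ are covariances of spins in an external field, so they are nonnegative by the FKG inequality. Therefore $H$ is submodular:
\[
  H(E\cup E')+H(E\cap E')\le H(E)+H(E').
\]

\begin{lemma}\label{L:lovasz}
If $u:\T\to[0,1]$ is a convex combination of translates of $1_E$, then
\[
  \int_\RR H(\{u>t\})\,dt\le H(E).
\]
\end{lemma}

\begin{proof}
This is the usual greedy argument; see \cite{Lo}. List the sites $x_1,x_2,\dots$ in decreasing order of $u$. Let $E_k=\{x_1,\dots,x_k\}$ and $q(x_k)=H(E_k)-H(E_{k-1})$. Each level set of $u$ is some $E_k$, so the integral equals $\sum_xq(x)u(x)$. If $x_k\in A$, submodularity gives $q(x_k)\le H(A\cap E_k)-H(A\cap E_{k-1})$. Summing, $\sum_{x\in A}q(x)\le H(A)$. Average this over the translates $A$ of $E$.
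\end{proof}

The next lemma connects $H$ with the position of the plus phase.

\begin{lemma}\label{L:pin}
Uniformly in $E\subset\T$,
\[
  H(E)=-\log\EE\,e^{-2m^*\lambda|Z\sd E|}+O(\kappa N^{d-1}).
\]
\end{lemma}

\begin{proof}
The variables
\[
  \lambda\sum_x\eta_E(x)\sigma_x\qquad\text{and}\qquad\lambda m^*\sum_x\eta_E(x)\eta_Z(x)=\lambda m^*(N^d-2|Z\sd E|)
\]
are bounded by $\lambda N^d=o(N^{d-3/4})$. By Lemma \ref{L:bulk}, they differ by at most $\lambda N^{d-1/4}\le\kappa N^{d-1}$ outside an event of probability $\exp(-N^{d-3/4})$. Hence
\[
  F(\lambda\eta_E)=\lambda m^*N^d+\log\EE\,e^{-2m^*\lambda|Z\sd E|}+O(\kappa N^{d-1}).
\]
For $E=\T$ the expectation is at least $P(Z=\T)\ge1/3$, by (\ref{E:bad}) and spin symmetry.
\end{proof}

Next we bound $H$ from below for sets which are nearly flat in many tiles.

\begin{lemma}\label{L:flat}
Let $R_i\subset\TT$ be tiles with normals $\nu_i$, such that the $R_i^h$ are disjoint. Suppose that within each $R_i$ the set $G\subset\T$ consists of the sites strictly above the midplane. Then for all $E\subset\T$,
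\[
  H(E)\ge(1-C\kappa)s^{d-1}\sum_ig(\nu_i)-\lambda|E\sd G|-C\kappa N^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $T=\sum_i(s^{d-1}\tau_n(\nu_i)-\log4)$. By Lemma \ref{L:ratio}, $P(\bigcap_i\Cut(R_i))\le e^{-T}$. By Lemma \ref{L:compare}, $T\ge(1-C\kappa)s^{d-1}\sum_ig(\nu_i)$. Since the tiles are disjoint, $T\le CN^d/h\le N^{d-3/4}$.

Let $X=(Z\sd G)\cup\I$. An open path violating $\Cut(R_i)$ lies in a large cluster. If its spin is $-1$, its sites are not in $Z$, so those above the midplane are in $X$. If its spin is $+1$, its sites are in $Z\cup\I$, so those below the midplane are in $X$. Each half of $R_i$ contains at least $h/2$ disjoint half-open layers of unit thickness which every such path must visit. Choose in each half the layer with fewest sites of $X$. This gives a set $S$ of at most $2|X|/h$ sites such that closing all bonds at $S$ produces $\bigcap_i\Cut(R_i)$. Summing over $S$ and using bounded energy, for $y\ge0$ we obtain
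\[
  P(|X|\le y)\le(N^d+1)^{2y/h}(1-p)^{-4dy/h}e^{-T}\le e^{m^*\lambda y-T}.
\]
If $|Z\sd E|=j$ and $|\I|\le N^{d-2/3}$, then $|X|\le j+|E\sd G|+N^{d-2/3}$. Summing over $j$ and using Lemma \ref{L:bulk},
\[
  \EE\,e^{-2m^*\lambda|Z\sd E|}\le(N^d+1)\,e^{\lambda|E\sd G|+\lambda N^{d-2/3}-T}+e^{-N^{d-3/4}}.
\]
The second term is smaller than the first. Now apply Lemma \ref{L:pin}.
\end{proof}

Together, Lemmas \ref{L:lovasz} and \ref{L:flat} handle sets with no regularity beyond a bound on their area.

\begin{proposition}\label{P:smooth}
If $E\subset\T$ and $|\partial_bE|\le2d\ell^dN^{d-1}$, then there is a smooth $u:\TT\to[0,1]$ such that
\[
  \|u-1_{\widehat E}\|_1\le C\kappa\ell^dN^d,\qquad H(E)\ge\int_{\TT}g(\nabla u)-C\kappa\ell^{d+2}N^{d-1}.
\]
\end{proposition}

\begin{proof}
Let $u$ be the convolution of $1_{\widehat E}$ with a standard mollifier of radius $\rho=\kappa N$. Its restriction to $\T$ is a convex combination of translates of $1_E$. The set $\widehat E$ has perimeter $|\partial_bE|$, so
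\begin{gather*}
  \|u-1_{\widehat E}\|_1\le C\rho|\partial_bE|,\qquad\|\nabla u\|_1\le|\partial_bE|,\\
  \|\nabla^2u\|_1\le C|\partial_bE|/\rho,\qquad\|\nabla u\|_\infty\le C/\rho .
\end{gather*}
This gives the first claim.

Partition $\TT$ into half-open cubes $Q$ of a common side $r\in[s/\kappa,2s/\kappa]$. Then
\begin{equation}\label{E:scales}
  r/\rho\le C\kappa^3,\qquad\lambda r^2/\rho\le C\kappa\ell^2,\qquad\lambda N^d/r\le\kappa N^{d-1}.
\end{equation}
Let $a$ be the function which is affine on each $Q$, and such that $a$ and $\nabla a$ have the same means on $Q$ as $u$ and $\nabla u$. Write $\xi_Q$ for its gradient on $Q$. Since $|\xi_Q|\le C/\rho$, the values of $a$ lie in $(-1,2)$. Two uses of the Poincar\'e inequality give
\begin{equation}\label{E:poincare}
  \sum_Q\int_Q|\nabla u-\xi_Q|\le\frac{Cr}{\rho}|\partial_bE|,\qquad\|u-a\|_1\le\frac{Cr^2}{\rho}|\partial_bE|.
\end{equation}
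At most $CN^d/r$ sites are within distance $d$ of a face of some $Q$, and $u-a$ is $(C/\rho)$-Lipschitz on each $Q$. Hence
\begin{equation}\label{E:discrete}
  \sum_{x\in\T}|u(x)-a(x)|\le\|u-a\|_1+CN^d/r.
\end{equation}

Fix $t\in(-1,2)$. For each $Q$ with $\xi_Q\ne0$, let $Q^\circ$ be the concentric cube of side $r-4ds$. Divide the hyperplane on which the affine function $a|_Q$ equals $t$ into cubes of side $s+3h$. For each of these which meets $Q^\circ$, take the concentric parallel tile with normal $\xi_Q/|\xi_Q|$. The $h$-neighborhoods of these tiles are disjoint and lie in $Q$. If $k_Q(t)$ is their number, the coarea formula gives
\[
  \int_{-1}^2k_Q(t)\,dt\ge\frac{|Q^\circ||\xi_Q|}{(s+3h)^{d-1}}\ge(1-C\kappa)s^{1-d}|Q||\xi_Q|.
\]
Apply Lemma \ref{L:flat} to the tiles from all the cubes $Q$, with $G=\{a>t\}\cap\T$ and with $\{u>t\}\cap\T$ in place of $E$. Integrating over $t\in(-1,2)$ and using Lemma \ref{L:lovasz},
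\[
  H(E)\ge(1-C\kappa)\sum_Q|Q|g(\xi_Q)-\lambda\sum_{x\in\T}|u(x)-a(x)|-C\kappa N^{d-1}.
\]
The second claim now follows from (\ref{E:scales})--(\ref{E:discrete}).
\end{proof}

The quantitative Wulff inequality of Figalli, Maggi and Pratelli \cite{FMP} states that for $A\subset\RR^d$ of finite perimeter and volume $a\in(0,\infty)$,
\begin{equation}\label{E:fmp}
  \W_g(A)\ge w(g)a^\gamma\bigl(1+c(d)\mathcal A(A)^2\bigr),\qquad\mathcal A(A)=\inf_z\frac{|A\sd(z+\K_g(a))|}{a}.
\end{equation}
We need a version on the torus. For $A\subset\TT$ let
\[
  \Delta_{g,V}(A)=N^{-d}\min_z|A\sd(z+\K_g(V))|.
\]

\begin{lemma}\label{L:stability}
If $v_0(d)$ is small enough, then for $V/N^d\in J$ and all $A\subset\TT$ of finite perimeter,
\[
  \W_g(A)\ge w(g)V^\gamma+cN^{d-1}\Delta_{g,V}(A)^2-\frac CN\bigl||A|-V\bigr|.
\]
\end{lemma}

\begin{proof}
Rescale so that $N=1$ and $|\K_g|=1$. Then $w(g)=d$. Since $\K_g$ is symmetric and convex, $g$ is bounded above and below on the unit sphere by constants depending only on $d$.

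Let $a=|A|$. If $|a-V|>V/2$, the right side is negative for large $C$. Otherwise we may replace $V$ by $a\le2v_0$, since $V^\gamma$ and $\Delta_{g,V}(A)^2$ are Lipschitz in $V$ on this range. So it suffices to prove (\ref{E:fmp}) on the torus for $a\le2v_0$, with a smaller $c(d)$. In the rest of the proof constants depend only on $d$. Since $\mathcal A\le2$, we may assume $\W_g(A)\le(1+\ep_0)da^\gamma$ with $\ep_0$ small.

Cut the torus open along $d$ coordinate hyperplanes, each meeting $A$ in area at most $a$. This increases $\W_g(A)$ by at most $Ca$. By (\ref{E:fmp}), $\mathcal A(A)\le C(\ep_0+a^{1/d})^{1/2}$. Translate $A$ so that the optimal $z$ is $0$. For $t\in(1/8,1/4)$ let $A_t=A\cap[-t,t]^d$ and $b(t)=|A\setminus A_t|$. Then $b(t)/a\le\mathcal A(A)$, which is small. Apply (\ref{E:fmp}) to $A_t$ and the isoperimetric inequality of the torus to $A\setminus A_t$. For almost every $t$ this gives
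\[
  \W_g(A)+C_1|b'(t)|\ge d(a-b(t))^\gamma\bigl(1+c\mathcal A(A_t)^2\bigr)+c_1b(t)^\gamma .
\]
There is such a $t$ with $C_1|b'(t)|\le c_1b(t)^\gamma/2$. Otherwise $b>0$ and $(b^{1/d})'\le-c$ almost everywhere on $(1/8,1/4)$, which is impossible for small $v_0$. For this $t$, writing $b=b(t)$,
\[
  da^\gamma-d(a-b)^\gamma\le d(b/a)^{1/d}b^\gamma\le c_1b^\gamma/4 .
\]
Hence $\W_g(A)\ge da^\gamma+ca^\gamma\bigl(\mathcal A(A_t)^2+(b/a)^\gamma\bigr)$. Since $\mathcal A(A)\le\mathcal A(A_t)+2b/a$, this is enough.
\end{proof}

\begin{theorem}\label{T:upper}
For $m\in\M(J)$, $V=V(m)$ and $0\le\theta\le1$,
\[
  P\bigl(M=m,\ \Delta_{g,V}(\widehat Z)\ge\theta\bigr)\le\exp\bigl(-w(g)V^\gamma-c\theta^2N^{d-1}+C\kappa\ell^{d+2}N^{d-1}\bigr).
\]
\end{theorem}

\begin{proof}
Let $\mathcal E$ be the class of sets $E\subset\T$ with
\[
  |\partial_bE|\le2d\ell^dN^{d-1},\qquad\bigl||E|-V\bigr|\le N^{d-1/4}/m^*,\qquad\Delta_{g,V}(\widehat E)\ge\theta .
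\]
By (\ref{E:area}) and Lemma \ref{L:bulk}, it suffices to bound $P(Z\in\mathcal E)$.

Let $E\in\mathcal E$, take $u$ from Proposition \ref{P:smooth}, and let $A_t=\{u>t\}\subset\TT$. Lemma \ref{L:stability} gives, for almost every $t\in(0,1)$,
\[
  \W_g(A_t)\ge w(g)V^\gamma+c\theta^2N^{d-1}-\frac CN\bigl(|A_t\sd\widehat E|+N^{d-1/4}\bigr).
\]
The integrals over $t$ of $\W_g(A_t)$ and $|A_t\sd\widehat E|$ are $\int g(\nabla u)$ and $\|u-1_{\widehat E}\|_1$. Hence
\begin{equation}\label{E:Hlower}
  H(E)\ge w(g)V^\gamma+c\theta^2N^{d-1}-C\kappa\ell^{d+2}N^{d-1}.
\end{equation}

Partition $\T$ into boxes with sides between $\sqrt N$ and $2\sqrt N$. The \emph{pattern} of $E$ is the union of the boxes more than half filled by $E$. By (\ref{E:iso}), $E$ differs from its pattern in at most $C\sqrt N|\partial_bE|$ sites. So two members of $\mathcal E$ with the same pattern differ in at most $N^{d-1/4}$ sites. Choose one member for each pattern that occurs. There are at most $2^{N^{d/2}}\le e^{\kappa N^{d-1}}$ of them, and for each, Lemma \ref{L:pin} gives
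\[
  P(|Z\sd E|\le N^{d-1/4})\le\exp\bigl(-H(E)+C\kappa N^{d-1}\bigr).
\]
Sum these bounds and use (\ref{E:Hlower}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:free}]
Take $g=g_n$ and $\theta=0$ in Theorem \ref{T:upper}. With Theorem \ref{T:lower} this gives
\begin{equation}\label{E:twosided}
  |f(m)-w(g_n)V(m)^\gamma|\le CN^{d-1-\alpha}(\log N)^{d+2}
\end{equation}
for both $n=N$ and $n=2N$. We may assume $J$ has nonempty interior, so that $\M(J)\ne\emptyset$ for all large $N$. Since $f(m)$ does not depend on $n$,
\[
  |w(g_N)-w(g_{2N})|\le CN^{-\alpha}(\log N)^{d+2}.
\]
Sum this along $N,2N,4N,\dots$ and use Lemma \ref{L:compare} to identify the limit. We get $|w(g_N)-w(\tau)|\le CN^{-\alpha}(\log N)^{d+2}$. Substitute this in (\ref{E:twosided}).
\end{proof}

Dividing the bound of Theorem \ref{T:upper} for $g=\tau$ by the lower bound in Theorem \ref{T:free} gives a rate in the $L^1$ theorem.

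\begin{corollary}\label{C:L1}
If $0<a<\alpha/2$, then with $P_m$-probability tending to $1$, uniformly in $m\in\M(J)$, some translate $W$ of $\K_\tau(V(m))$ satisfies $|\widehat Z\sd W|\le N^{d-a}$.
\end{corollary}

\section{The Cost of Changing the Magnetization}\label{S:change}

Theorem \ref{T:free} suggests that the slope of $f$ is of order $1/N$, but its error term hides small changes in $m$. We now show that nearly this slope bound holds on all scales.

\begin{proposition}\label{P:lip}
Let $\ep>0$. For large $N$ and all $m,m'\in\M(J)$,
\[
  |f(m)-f(m')|\le1+N^{-1+\ep}|m-m'|.
\]
\end{proposition}

The proof uses two upper bounds on the second difference
\[
  f_2(m,t)=f(m+t)+f(m-t)-2f(m),\qquad t\text{ even}.
\]
Recall that $f\ge0$, and that $f\le CN^{d-1}$ on $\M(J)$.

\begin{lemma}\label{L:gauss}
For $m\in\M(J)$ and even $t$ with $|t|\le cN^d$, we have $f_2(m,t)\le1+Ct^2/N^d$.
\end{lemma}

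\begin{proof}
Let $k$ be the number of isolated sites in $\omega$, and $Y$ the total spin of the other sites. Given $k$ and $Y$, the variable $M-Y$ is a sum of $k$ independent fair signs; call its mass function $q_k$. The second differences of $\log q_k$ with step $2$ are at least $-C/k$ on $[-k/2,k/2]$. Therefore
\begin{equation}\label{E:binom}
  q_k(j)^2\le e^{Ct^2/k}q_k(j+t)q_k(j-t)\qquad\text{for }|j|,|t|\le k/4 .
\end{equation}
Let $G$ be the event that $k\ge c_1N^d$ and $|m-Y|\le k/4$. For small $c_1$, bounded energy and Hoeffding's inequality give
\[
  P(M=m,G^c)\le e^{-cN^d}\le\tfrac13P(M=m).
\]
For $|t|\le c_1N^d/4$, (\ref{E:binom}) and the Cauchy--Schwarz inequality then give
\[
  \tfrac49P(M=m)^2\le\bigl(\EE[1_Gq_k(m-Y)]\bigr)^2\le e^{Ct^2/N^d}P(M=m+t)P(M=m-t).\qedhere
\]
\end{proof}

\begin{lemma}\label{L:reflect}
For $m\in\M(J)$ and $|t|\le m^*V(m)$, there is an even $t'$ with $|t'-t|\le CN^{d-1}$ and $f_2(m,t')\le C\log N$.
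\end{lemma}

\begin{proof}
For $j\in\ZZ/N\ZZ$, let $A_j$ be the total spin in $\{0<x_1-j<N/2\}$ minus the total spin in $\{N/2<x_1-j<N\}$. The shape $W$ has diameter less than $N/4$. By Corollary \ref{C:L1} and Lemma \ref{L:bulk}, with $P_m$-probability at least $1/2$ we therefore have $A_j\ge m^*V(m)$ for one $j$ and $A_j\le-m^*V(m)$ for another. Since $|A_{j+1}-A_j|\le CN^{d-1}$, some $A_j$ is then within $CN^{d-1}$ of $t$. So there are deterministic $j$ and $t'$ with $|t'-t|\le CN^{d-1}$ and
\begin{equation}\label{E:pigeon}
  P(M=m,A_j=t')\ge cN^{-d}P(M=m).
\end{equation}

Let $M^\pm=(M\pm A_j)/2$. The variable $M^+$ depends only on the spins in $\{0\le x_1-j\le N/2\}$, and the reflection $x_1\mapsto2j-x_1$ takes it to $M^-$. The Ising measure is positive under this reflection \cite{FILS}. (For odd $N$ the halves meet along one plane of sites and one plane of bonds. The usual proof applies, since $e^{\beta\sigma\sigma'}=\cosh\beta+\sigma\sigma'\sinh\beta$.) The associated Cauchy--Schwarz inequality gives
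\[
  P(M^+=y,M^-=y')^2\le P(M^+=M^-=y)\,P(M^+=M^-=y').
\]
With $y=(m+t')/2$ and $y'=(m-t')/2$ this implies
\[
  P(M=m,A_j=t')^2\le P(M=m+t')P(M=m-t').
\]
Together with (\ref{E:pigeon}), this shows that $t'$ is even and proves the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:lip}]
Suppose that for some $\theta\in[0,1)$, and for every $J$ with constants depending on $J$,
\begin{equation}\label{E:hyp}
  f_2(m,t)\le CN^{d-1-\theta}\qquad\text{for }m\in\M(J),\ |t|\le cN^d.
\end{equation}
This holds for $\theta=0$. Let $\theta'=(1+\theta)/2$. We claim that
\begin{equation}\label{E:concl}
  |f(m)-f(m')|\le1+CN^{-\theta'}|m-m'|\qquad\text{for }m,m'\in\M(J).
\end{equation}
Put $t=m'-m\ne0$ and $D(t)=f(m)-f(m+t)$. Then $2D(t)=D(2t)+f_2(m+t,t)$. Let $k\ge0$ be least with $2^k|t|\ge c_1N^d$. Take $c_1$ so small that (\ref{E:hyp}) and Lemma \ref{L:gauss}, for a slightly larger interval, apply to $f_2(m+2^jt,2^jt)$ for all $j<k$. Since $D(2^kt)\le f(m)\le CN^{d-1}$,
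\begin{align*}
  D(t)&=2^{-k}D(2^kt)+\sum_{j<k}2^{-j-1}f_2(m+2^jt,2^jt)\\
  &\le\frac{C|t|}N+1+C|t|\sum_{j\ge0}\min\Bigl(\frac{2^j|t|}{N^d},\frac{N^{d-1-\theta}}{2^j|t|}\Bigr)\le1+CN^{-\theta'}|t|.
\end{align*}
Exchanging $m$ and $m'$ proves (\ref{E:concl}).

By (\ref{E:concl}) for a larger interval, replacing $t'$ by $t$ in Lemma \ref{L:reflect} changes $f_2$ by at most $CN^{d-1-\theta'}$. So (\ref{E:hyp}) holds with $\theta'$ in place of $\theta$. After finitely many repetitions we have $\theta'>1-\ep$ in (\ref{E:concl}).
\end{proof}

\section{Proofs of the Shape and Single Contour Theorems}\label{S:shape}

Fix $\delta$ as in Theorem \ref{T:main}. Choose $\delta',a,b,\ep$ with
\[
  d\delta<d\delta'<a<\alpha/2,\qquad0<b<\min(a-d\delta',\delta'/2),\qquad\ep=\delta'/(2d).
\]
By Proposition \ref{P:lip}, for $m\in\M(J)$ and $0\le t\le cN^d$,
\begin{equation}\label{E:window}
  P(|M-m|\le t)\le N^{d+1}\exp(N^{-1+\ep}t)\,P(M=m).
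\end{equation}

This lets us transfer local estimates to $P_m$. Let $x\in\T$, and let $r$ be an integer with $20\ell\le r\le N^{1-\delta}$. Let $\mathcal F$ be generated by the spins outside $\Lambda=\Lambda_{3r-1}(x)$. On $\{M=m\}$ the sum of these spins is within $|\Lambda|$ of $m$, and this in turn implies $|M-m|\le2|\Lambda|$. So for every event $B$,
\begin{equation}\label{E:transfer}
  P_m(B)\le N^{d+1}\exp(CN^{-1+\ep}r^d)\,\max P(B\mid\mathcal F).
\end{equation}

The spins outside $\Lambda$ may force an interface through it. The next lemma shows that they have little effect when the minority phase occupies little volume. Define
\[
  Y(x,r)=\min\bigl(|\Lambda_r(x)\setminus Z^+|,\ |\Lambda_r(x)\setminus Z^-|\bigr).
\]

\begin{lemma}\label{L:surgery}
Let $20\ell\le r\le N^{1-\delta}$ and $y\ge0$. Let $B$ be an event depending on the bonds of $\Lambda_{r+8\ell}(x)$, with probability at most $\pi$ under every FK measure on that cube. Then for $m\in\M(J)$,
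\[
  P_m\bigl(B,\ Y(x,2r)\le y\bigr)\le\pi N^{d+2}\exp\bigl(Cy/r+CN^{-1+\ep}r^d\bigr).
\]
\end{lemma}

\begin{proof}
Given $\mathcal F$, the bonds meeting $\Lambda$ have law $\psi(\,\cdot\mid\mathcal D)$. Here $\psi$ is the wired measure, and $\mathcal D$ is the event that no open path joins boundary sites of opposite spins. For an integer $t\in(3r/2,2r]$ and a sign $\iota$, define an event $G_{t,\iota}$ as follows: after all bonds of $\Lambda_t(x)$ are closed, $\mathcal D$ holds and at most $3y/r$ sites of $\partial\Lambda_t(x)$ are joined to boundary sites of spin $\iota$. This event does not depend on the bonds of $\Lambda_t(x)$.

Suppose $\mathcal D$ holds and $Y(x,2r)\le y$, say $|\Lambda_{2r}(x)\setminus Z^{-\iota}|\le y$. A site of $\Lambda_{2r}(x)$ joined to a boundary site of spin $\iota$ lies in a large cluster of spin $\iota$, so it is not in $Z^{-\iota}$. There are thus at most $y$ such sites, and by averaging $G_{t,\iota}$ holds for some $t$.

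On $G_{t,\iota}$, closing the bonds of $\Lambda_t(x)$ at the at most $3y/r$ designated sites ensures $\mathcal D$. Indeed, an open path starting from a boundary site of spin $\iota$ can then use no bond of $\Lambda_t(x)$. Hence
\[
  \psi(\mathcal D)\ge(1-p)^{6dy/r}\psi(G_{t,\iota}).
\]
On the other hand $\psi(B\cap G_{t,\iota})\le\pi\psi(G_{t,\iota})$. Summing over $t$ and $\iota$,
\[
  P\bigl(B,\ Y(x,2r)\le y\mid\mathcal F\bigr)\le2r\pi e^{Cy/r}.
\]
Now use (\ref{E:transfer}).
\end{proof}

\begin{lemma}\label{L:recursion}
With $P_m$-probability tending to $1$, uniformly in $m\in\M(J)$,
\begin{equation}\label{E:recursion}
  |\I\cap\Lambda_r(x)|\le\ell^d\Bigl(\frac{Y(x,2r)}r+N^{-1+\ep}r^d\Bigr)
\end{equation}
for all $x\in\T$ and all integers $r$ with $20\ell\le r\le N^{1-\delta}$.
\end{lemma}

\begin{proof}
Fix $x$, $r$ and an integer $y\in[0,N^d]$, and put $q=y/r+N^{-1+\ep}r^d$. By (\ref{E:bad}), Lemma \ref{L:surgery} applies to $B=\{|\I\cap\Lambda_r(x)|>\ell^dq\}$ with
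\[
  \pi=\exp\bigl(-\tfrac12c_0\ell-\tfrac12c_0\ell\,33^{-d}q\bigr).
\]
Since $\ell\to\infty$, we get $P_m(B,\,Y(x,2r)=y)\le N^{d+2}e^{-c_0\ell/2}$. If $K$ is large, the sum over $x$, $r$ and $y$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume that (\ref{E:recursion}) holds, that $W$ is as in Corollary \ref{C:L1}, and, by (\ref{E:area}), that $|\I|\le\ell^dN^{d-1}$. Let $r_0$ be the largest power of $2$ not exceeding $N^{1-\delta'}$. Let $x$ be a site at distance at least $3dr_0$ from $\partial W$. We show that
\begin{equation}\label{E:density}
  |\I\cap\Lambda_r(x)|\le N^{-b}r^{d-1}
\end{equation}
for every $r\in[20\ell,r_0]$ which is a power of $2$.

The cube $\widehat{\Lambda_{2r_0}(x)}$ lies on one side of $\partial W$, so
\[
  Y(x,2r_0)\le|\widehat Z\sd W|+|\I|\le2N^{d-a}.
\]
By (\ref{E:recursion}),
\[
  |\I\cap\Lambda_{r_0}(x)|\le\ell^d\bigl(CN^{d\delta'-a}+N^{-\delta'/2}\bigr)r_0^{d-1},
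\]
which gives (\ref{E:density}) for $r_0$. Suppose (\ref{E:density}) holds for $2r$, where $20\ell\le r\le r_0/2$. Every bond leaving $Z$ has an end in $\I$, so (\ref{E:iso}) gives
\[
  Y(x,2r)\le C|\I\cap\Lambda_{2r}(x)|^{1/\gamma}\le CN^{-b/\gamma}r^d .
\]
By (\ref{E:recursion}) again,
\[
  |\I\cap\Lambda_r(x)|\le\ell^d\bigl(CN^{-b/\gamma}+N^{-\delta'/2}\bigr)r^{d-1}\le N^{-b}r^{d-1},
\]
since $\gamma<1$. This proves (\ref{E:density}). For the smallest such $r$ we have $r<40\ell$, and the right side of (\ref{E:density}) is less than $1$. Hence \emph{every site at distance at least $3dr_0$ from $\partial W$ is good}.

Let $U^+$ and $U^-$ be the sets of points of $\TT$ inside and outside $W$ at distance at least $4dr_0$ from $\partial W$. Both are connected. Since $W$ is convex and contains a ball of radius $cN$, every point of $W$ is within $Cr_0$ of $U^+$, and every point of $\TT\setminus W$ is within $Cr_0$ of $U^-$.

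The sites within sup-distance $1/2$ of $U^\pm$ form a $*$-connected set of good sites. Their local clusters therefore lie in a single cluster $C^\pm$. Its spin is $\pm1$ because $|\widehat Z\sd W|=o(N^d)$. It is the only large cluster containing a site of $U^\pm$, and it passes within $C\ell$ of every point of $U^\pm$. Since $r_0=o(N^{1-\delta})$, this proves (ii). Each point of $\partial W$ is within $Cr_0$ of both $Z^+$ and $Z^-$, hence within $Cr_0$ of $\I$. We have also seen that $\I$ lies within $3dr_0$ of $\partial W$. This proves (i).

For (iii), let $r=\lfloor(\log N)^3\rfloor$. If $x\in D^\pm$, then $\Lambda_{2r}(x)\subset Z^\pm$. So $Y(x,2r)=0$, and
\[
  \sum_{y\in\Lambda_r(x)}(\sigma_y\mp m^*)=\sum_{y\in\Lambda_r(x)}\sigma_y(1-\chi_y)\ \pm\sum_{y\in\Lambda_r(x)}(\chi_y-m^*).
\]
For $t=\frac12|\Lambda_r|(\log N)^{-1/2}$, the bound in (\ref{E:azuma}) is at most $\exp(-c(\log N)^2)$. Given $\mathcal F$ and the bonds, the clusters contributing to the first sum on the right have independent fair signs. By Lemma \ref{L:local} and (\ref{E:transfer}), this sum exceeds $t$ in absolute value with $P_m$-probability $o(N^{-d})$. By Lemma \ref{L:surgery} with $y=0$, the same bound holds for the event that $Y(x,2r)=0$ and the second sum exceeds $t$ in absolute value. A union bound over $x$ proves (iii).
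\end{proof}

\begin{proof}[Proof of Theorem \ref{T:single}]
We keep the notation of the last proof. The number of connected sets of $k$ plaquettes containing a given one is at most $C(d)^k$. A bond is closed with conditional probability at most $2e^{-2\beta}$. Let $B_x$ be the event that the plaquette of some bond at $x$ belongs to a connected set of $\lceil\ell/4\rceil$ plaquettes of closed bonds. For large $\beta$, Lemma \ref{L:surgery} applies to $B_x$ with $r=20\ell$, $y=0$ and $\pi=e^{-\ell}$. So with probability tending to $1$, $B_x$ fails whenever $Y(x,40\ell)=0$. Bonds between opposite spins are closed, so no large contour then meets $U^+\cup U^-$.

Every contour $\Gamma$ now lies in a ball of radius $N/4$. It is a cycle modulo $2$, so it is the plaquette boundary of a unique set $\Int(\Gamma)$ of sites in its convex hull. If $\Gamma$ is large, then $\Int(\Gamma)$ contains no site of $U^-$, and it contains either all or none of the sites of $U^+$. In the first case call $\Gamma$ \emph{essential}.

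Suppose there is an inessential large contour, or there are two essential ones. Let $\Gamma$ denote that contour, or the union of the two. Then $\Gamma$ is the plaquette boundary of a set $A$ of sites outside $U^+\cup U^-$. Thus $|A|\le CN^{d-\delta'}$, and by (\ref{E:iso}),
\[
  |A|\le C|A|^{1/d}|\Gamma|\le CN^{1-2\ep}|\Gamma|.
\]
Fix any deterministic pair $(\Gamma,A)$ satisfying these bounds. Reversing the spins of $A$ removes $\Gamma$ and changes $M$ by at most $2|A|$. By (\ref{E:window}),
\[
  P_m(\Gamma\text{ is present})\le N^{d+1}\exp\bigl(-2\beta|\Gamma|+2N^{-1+\ep}|A|\bigr)\le N^{d+1}e^{-\beta|\Gamma|}.
\]
Sum over all $\Gamma$ consisting of one or two connected sets of at least $\ell$ plaquettes. For large $\beta$ and $K$ the sum tends to $0$. So with probability tending to $1$ there is at most one large contour, and it is essential.

There must be one. A cluster cannot cross a contour, so $C^+$ and $C^-$ both avoid the interior of every contour which is not large. A lattice path from $C^+$ to $C^-$ crosses each such contour an even number of times, while its ends have opposite spins.

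Finally, the large contour avoids $U^+\cup U^-$ and separates $U^+$ from $U^-$. Its Hausdorff distance from $\partial W$ is therefore at most $Cr_0\le N^{1-\delta}$.
\end{proof}

\end{document}
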